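\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\zz}{\boldsymbol z}
\numberwithin{equation}{section}

\title[CMC foliations of asymptotically complex hyperbolic manifolds]{Foliations by constant mean curvature spheres for asymptotically complex, quaternionic and octonionic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a manifold of positive mass which is asymptotic to a complex, quaternionic or octonionic hyperbolic space is foliated near infinity by strictly stable spheres of constant mean curvature (CMC). Every stable CMC boundary enclosing a sufficiently large compact set is a leaf, with no assumption on its topology or on its inner and outer radii. The barycenters of the leaves converge and define a center of mass. As an application, we obtain a canonical foliation of asymptotically complex hyperbolic K\"ahler manifolds under a lower bound on the scalar curvature.
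\end{abstract}

\maketitle

\section{Introduction}
Besides the real hyperbolic spaces, the negatively curved symmetric spaces are $\mathbb CH^n$ and $\mathbb HH^n$, with $n\geq2$, and the plane $\mathbb OH^2$. Throughout the paper $X$ is one of these. In polar coordinates its metric is
\[
g_0=dr^2+\sinh^2r\;g_{\mathcal H}+\tfrac14\sinh^22r\;g_{\mathcal V},
\]
where $g_{\mathcal H}+g_{\mathcal V}$ is the splitting of the round metric of the unit sphere $\Sp$ given by the Hopf fibration. The ranks $(m_1,m_2)$ of $\mathcal H$ and $\mathcal V$ are $(2n-2,1)$, $(4n-4,3)$ and $(8,7)$, respectively. A sphere of radius $R$ has constant mean curvature (CMC)
\[
h(R)=m_1\coth R+2m_2\coth 2R,
\]
which decreases to $Q:=m_1+2m_2\geq4$. In $X$ such spheres can be centered anywhere. We ask whether a manifold which is only asymptotic to $X$ contains large CMC spheres, and whether its mass singles out one family of them.

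For asymptotically Schwarzschild manifolds this question was answered by Huisken-Yau \cite{HY} and Ye \cite{Ye}, and the resulting foliation defines a center of mass. Qing-Tian \cite{QT} proved that the leaves are the only stable CMC spheres enclosing a large compact set; see \cite{CE}, \cite{EK} for later developments. For asymptotically real hyperbolic $3$-manifolds, Neves-Tian \cite{NT1}, \cite{NT2} proved existence, and uniqueness under a pinching condition on the inner and outer radii. Nerz \cite{Ne} weakened their asymptotic assumptions, and Cederbaum-Cortier-Sakovich \cite{CCS} identified the limit of the barycenters. Other conformal infinities were treated by Mazzeo-Pacard \cite{MP}.

In the complex hyperbolic setting, Herzlich \cite{He} and Boualem-Herzlich \cite{BH} proved scalar curvature rigidity for K\"ahler metrics, and Maerten-Minerbe \cite{MM} introduced a mass and proved a positive mass theorem. To our knowledge, neither existence nor uniqueness of the Huisken-Yau foliation was known in this setting, or for the other two geometries. Even in the model $\mathbb CH^n$, stable CMC boundaries were shown to be spheres only recently, in Kalaj's solution \cite{Ka} of the Gromov-Ros isoperimetric conjecture.

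We settle both questions for all three geometries. We consider metrics whose volume form approaches that of $g_0$ at a rate $e^{-\tau r}$, for any $\tau>Q$, while the metric itself may converge at the slower rate $e^{(2-\tau)r}$, see Definition \ref{def:as}. The leading terms define a \emph{mass function} $U:X\to\mathbb R$. We say that the mass is \emph{positive} if $\Hess U>0$ and $U$ grows at the natural rate, see Definition \ref{def:mass}. This is the counterpart of a future timelike mass vector. In this case $U$ has a unique minimum point $\zz$.

\begin{thm}\label{main}
Let $(M,g)$ be asymptotic to $X$ of order $\tau>Q$, with positive mass. There is a smooth family $\{\Sigma^R\}_{R\geq R_0}$ of embedded spheres in $M$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma^R$ has constant mean curvature $h(R)$ and is strictly stable.
\item The spheres $\Sigma^R$ foliate the complement of a bounded open set.
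\item There is a compact set $B\subset M$ such that, if a bounded open set contains $B$ and has smooth stable CMC boundary, then this boundary is one of the $\Sigma^R$.
\item The barycenter $p(R)\in X$ of the region bounded by $\Sigma^R$ converges to $\zz$, and $d(p(R),\cdot)=R+O(e^{(2-\tau)R})$ on $\Sigma^R$.
\end{enumerate}
\end{thm}

Stability always refers to volume preserving variations. In (iii) the boundary is not assumed to be connected, and no bound on its area, curvature or outer radius is required. Some hypothesis on the mass is needed, since (iii) fails in $X$. For K\"ahler metrics a curvature bound suffices.

\begin{cor}\label{kahler}
Let $(M,g)$ be a complete connected K\"ahler manifold of complex dimension $n\geq2$. Suppose that the complement of a compact set is biholomorphic to a shell $\{c<|z|<1\}$, with $|z|\to1$ at infinity, on which the K\"ahler form is
\begin{equation}\label{pot}
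\tfrac i2\,\partial\bar\partial\left(-\log(1-|z|^2)+(1-|z|^2)^na(z)\right),
\end{equation}
where $a$ is smooth up to $|z|=1$. If $\mathrm{Scal}_g\geq-4n(n+1)$, then either $M$ is isometric to $\mathbb CH^n$ or the conclusions of Theorem \ref{main} hold.
\end{cor}

Large spheres in $X$ grow at two different rates, so they do not rescale to a round sphere. Their dimension is also at least three. Thus the uniformization arguments of \cite{NT1} are not available. We proceed instead by moving the pole of the polar coordinates of a region while keeping its coordinate description fixed. The volume is then a harmonic function of the pole, and the area is superharmonic. Taking the trace of the second variation at the volume median is the idea of \cite{Ka}, where radial stretches of the exact model are used; compare also Frank-Lieb \cite{FL}. We turn it into an estimate that survives perturbation of the metric, uniformly in the position of the region. The center is then located by a balancing identity for Killing fields, which plays the role of the flux in \cite{QT} and of the Kazdan-Warner identity in \cite{NT1}. The leaves are constructed by a Lyapunov-Schmidt reduction, as in \cite{Ye}, \cite{EK}.

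\section{Preliminaries and notations}
\subsection{Main definitions and notations}
Geometric quantities without a subscript $g$ refer to $g_0$, whose sectional curvatures lie in $[-4,-1]$. Let $G$ be the identity component of the isometry group. Fix $o\in X$ and set $r=d(o,\cdot)$, $r_p=d(p,\cdot)$ and $|p|=d(o,p)$. We identify $\Sp\subset T_oX$ with the ideal boundary, and $d\theta$ is its invariant probability measure. The Busemann functions $b_\theta$ vanish at $o$.

Balls and spheres are denoted by $B_R(p)$ and $S_R(p)$, their volume and area by $V(R)$ and $A(R)$. The nonzero eigenvalues of $\Hess r_p$ are $\coth r_p$ and $2\coth2r_p$, with multiplicities $m_1$ and $m_2$. For some $a_0>0$,
\[
A(R)\sim a_0e^{QR},\qquad h=\frac{A'}A,\qquad q:=-h'=\frac{m_1}{\sinh^2R}+\frac{4m_2}{\sinh^22R}.
\]
Let $x=(r,\theta)$ and $p=(|p|,\xi)$, and let $\alpha$ be the angle between $\theta$ and $\xi$. Set $\zeta=\cos\alpha+i\beta$, where $\beta$ is the length of the projection of $\theta$ on $\mathcal V_\xi$. The law of cosines of $X$ gives
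\begin{equation}\label{cos}
\cosh r_p(x)=\big|\cosh r\cosh|p|-\zeta\sinh r\sinh|p|\big|,\qquad e^{b_\theta(p)}=\big|\cosh|p|-\zeta\sinh|p|\big|.
\end{equation}

\begin{dfn}\label{def:as}
Let $(M,g)$ be complete, with the complement of a compact set identified with the complement of a closed ball in $X$. Write $dV_g=(1+\phi)\,dV$ and $g^{-1}=g_0^{-1}-k$. We say that $(M,g)$ is \textup{asymptotic to $X$ of order $\tau>Q$} if the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $j\geq0$,
\begin{equation}\label{decay}
|\nabla^j\phi|+|\nabla^j(k(dr,dr))|+e^{-r}|\nabla^j(k(dr,\cdot))|+e^{-2r}|\nabla^jk|=O(e^{-\tau r}),
\end{equation}
and every iterated Lie derivative of $(\phi,k)$ along Killing fields of $X$ also satisfies \eqref{decay}.
\item As $r\to\infty$, $e^{\tau r}\phi\to\phi_\infty(\theta)$ and $e^{\tau r}k(dr+\eta,dr+\eta)\to k_\infty(\theta,\eta)$, locally uniformly for $(\theta,\eta)\in T^*\Sp$.
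\end{enumerate}
\end{dfn}

We set $\sigma:=\tau-Q>0$, and we will often use that $\tau>4$. The function $k_\infty$ is a polynomial of degree at most two in $\eta|_{\mathcal H}$.

The components of $\theta$ solve $\Delta\theta=-q(r)\theta$ and oscillate by $O(e^{-r})$ on unit balls, so $|\nabla^j\theta|=O(e^{-r})$ for $j\geq1$. By \eqref{cos}, the same bound holds for $\nabla^j(r_p-r)$ when $p$ is bounded. Hence, for $\gamma$ in a compact subset of $G$, the pair $\gamma^*(\phi,k)$ and each of its derivatives in $\gamma$ satisfy \eqref{decay} uniformly.

\begin{dfn}\label{def:mass}
The \textup{mass function} of $(M,g)$ is
\[
U(p):=\int_\Sp\Big(\frac\tau\sigma\,\phi_\infty(\theta)-\frac12k_\infty\big(\theta,d_\theta b_\theta(p)\big)\Big)e^{\sigma b_\theta(p)}\,d\theta .
\]
The mass is \textup{positive} if $\Hess U>0$ on $X$ and $\liminf_{|p|\to\infty}e^{-\sigma|p|}U(p)>0$.
\end{dfn}

\begin{rem}\label{aspect}
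The mass is positive if $U=\int\mu\,e^{\sigma b_\theta}d\theta+\mathrm{const}$ with $\mu$ continuous, nonnegative and not identically zero. Indeed $\Hess e^{\sigma b_\theta}>0$, and $e^{b_\theta(p)}\geq\frac12e^{|p|}(1-\cos\alpha)$ by \eqref{cos}. This applies, for example, to $g=(1+\mu(\theta)e^{-\tau r})g_0$ with such a smooth $\mu$.
\end{rem}

By \emph{interpolation} we mean the fact that functions on a ball which are bounded in $C^{j+1}$ and converge uniformly also converge in $C^j$.

\subsection{Hypersurfaces}
A \emph{region} is a bounded open set $\Omega\ni o$ of $X$ with smooth boundary $\Sigma$ and outer normal $\nu$, whose \emph{inner radius} $r_0:=d(o,\Sigma)$ is large. Regions correspond to the smoothly bounded open sets of $M$ which contain a large compact set. The \emph{barycenter} of $\Omega$ is its volume median, that is, the minimum point $p$ of the strictly convex function $\int_\Omega d(\cdot,x)\,dV(x)$. It is characterized by
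\begin{equation}\label{bary}
\int_\Omega\theta_p(x)\,dV(x)=0,
\end{equation}
where $\theta_p(x)\in T_pX$ is the unit vector pointing to $x$.

The area element induced by $g$ is $(1+\Psi(x,\nu))\,dA$, where
\[
\Psi(x,\nu):=(1+\phi)\sqrt{1-k(\nu,\nu)}-1 .
\]
Up to a constant, the $g$-volume of $\Omega$ is $V_g(\Omega):=|\Omega|-\int_{X\setminus\Omega}\phi$. For $H\in\mathbb R$ we set
\[
\mathcal F_H(\Omega):=|\Sigma|_g-HV_g(\Omega)=|\Sigma|-H|\Omega|+E_H(\Omega),\qquad E_H(\Omega):=\int_\Sigma\Psi+H\int_{X\setminus\Omega}\phi .
\]
Then $\Sigma$ has constant mean curvature $H$ in $(M,g)$ if and only if $\Omega$ is critical for $\mathcal F_H$. It is \emph{stable} if the second variation of $\mathcal F_H$ is nonnegative on the normal variations which preserve $V_g$ to first order, and \emph{strictly stable} if it is positive definite on them. Comparison with coordinate spheres at the points of $\Sigma$ nearest to and farthest from $o$ shows that
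\begin{equation}\label{HQ}
H=Q+o(1)\qquad\text{as }r_0\to\infty.
\end{equation}

Given $p\in X$, let $\rho$ be the distance from the segment $[o,p]$, and set
\[
w:=e^{(2-\tau)r-2\rho},\qquad\text{so that}\qquad e^{-\tau r}\leq w\leq e^{(2-\tau)r},\quad|\nabla w|\leq\tau w.
\]
The constants below do not depend on $p$ or $\Omega$.

\begin{lem}\label{weight}
Outside $[o,p]$ we have
\begin{equation}\label{angle}
e^{-r}+e^{-r_p}+|\nabla r-\nabla r_p|\leq Ce^{-\rho},\qquad e^{-\rho}\leq Ce^{-r}/\sin\alpha.
\end{equation}
Moreover, every region satisfies $\left|\int_\Sigma w\langle\nu,\nabla r_p\rangle\right|\leq Ce^{-\sigma r_0}$.
\end{lem}
\begin{proof}
Clearly $\rho\leq\min(r,r_p)$. By comparison with curvature $-1$, a segment at distance $\rho$ is seen under an angle at most $Ce^{-\rho}$, and $\sinh\rho\geq\sinh r\sin\alpha$. This proves \eqref{angle}. Since $\dim\Sp\geq3$, the function $\sin^{-2}\alpha$ is integrable on $\Sp$, and so $\int_{\{r\geq r_0\}}w\leq Ce^{-\sigma r_0}$. The same bound holds for $w\,h(r_p)$, because $h(r_p)$ is integrable on $B_1(p)$ and $\tau-2>\sigma$. Now apply the divergence theorem to $w\nabla r_p$ on $X\setminus\Omega$.
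\end{proof}

For a unit vector $\nu$ at $x$, set $y(x,\nu):=\nu-\langle\nu,\nabla r\rangle\nabla r$.

\begin{lem}\label{Psi}
Let $(x_t,\nu_t)$ be unit vectors depending on parameters $t$, with bounded derivatives up to order $j$. Suppose that $y(x_t,\nu_t)$ and its derivatives up to order $j$ are bounded by $\lambda$. Then, for $\gamma$ in a compact subset of $G$, the function $\Psi(\gamma x_t,\gamma_*\nu_t)$ and its derivatives in $(t,\gamma)$ up to order $j$ are
\[
O\big(e^{(2-\tau)r}(e^{-r}+\lambda)^2\big).
\]
Along an orbit of the geodesic flow one can take $\lambda=C|y|$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{decay} for $\gamma^*(\phi,k)$ and the identity
\begin{equation}\label{knn}
k(\nu,\nu)=\langle\nu,\nabla r\rangle^2k(dr,dr)+2\langle\nu,\nabla r\rangle k(dr,y)+k(y,y).
\end{equation}
For the second, differentiate repeatedly the equation $\nabla_ty=-\Hess r(y,y)\nabla r-\langle\nu,\nabla r\rangle\nabla_y\nabla r$, which holds along geodesics.
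\end{proof}

\section{Round hypersurfaces}
\subsection{Sobolev inequality and definition of roundness}
The distribution $\mathcal H$ is bracket generating of step two, with homogeneous dimension $Q$. Writing $d_{\mathcal H}v=dv|_{\mathcal H}$ and $\bar v=\int v\,d\theta$, we therefore have the Sobolev-Poincar\'e inequality
\begin{equation}\label{sob}
\|v-\bar v\|_{L^{2^*}(\Sp)}\leq C\|d_{\mathcal H}v\|_{L^2(\Sp)},\qquad 2^*=\frac{2Q}{Q-2},
\end{equation}
see \cite{Je} and \cite[Section 11]{HK}.

Given a region and a point $p$, write $\nu=\nu_0\nabla r_p+\nu_1+\nu_2$, where $\nu_j$ lies in the eigenspace of $\Hess r_p$ with eigenvalue $j\coth(jr_p)$. We set
\[
s_j:=|\nu_j|^2,\qquad s:=s_1+s_2,\qquad D:=\int_\Sigma(s_1+s^2),\qquad I:=\int_\Sigma w.
\]
In this section we work with sequences of regions and omit the index.

\begin{dfn}\label{def:round}
A sequence of regions with $r_0\to\infty$ is \textup{round}, with centers $p$ and radii $R$, if $\Sigma$ is a radial graph about $p$ and
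\[
\sup_\Sigma\big(|r_p-R|+|\nu-\nabla r_p|\big)\to0,\qquad D=O(e^{-\sigma r_0}).
\]
\end{dfn}

The centers need not be bounded. For a round sequence $r_0=R-|p|+o(1)$, and $I=O(e^{-\sigma r_0})$ by Lemma \ref{weight}.

\subsection{Stability implies roundness}
For $p'$ near $p$, define $\Phi_{p'}$ as follows. If $x$ is the point at distance $t$ from $p$ on the ray to an ideal point, then $\Phi_{p'}(x)$ is the point at distance $t$ from $p'$ on the ray to the same ideal point. The next lemma is proved in Appendix \ref{app}.

\begin{lem}\label{pole}
Fix $x\neq p$ and a unit vector $\nu$ at $x$. Let $\vartheta$ be the endpoint of the ray from $p$ through $x$, and set $\ell(p')=b_\vartheta(p)-b_\vartheta(p')$. Let $x'=\Phi_{p'}(x)$, let $\nu'$ be the unit normal of $d\Phi_{p'}(\nu^\perp)$, and let $J(p')$ be the Jacobian of $\Phi_{p'}$ on $\nu^\perp$.
\begin{enumerate}[label=\textup{(\roman*)}]
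\item The Jacobian of $\Phi_{p'}$ at $x$ is $e^{Q\ell(p')}$, a harmonic function of $p'$.
\item At $p'=p$ we have $\Delta_{p'}J\leq-s_1-s^2$.
\item As functions of $p'\in B_1(p)$, both $J$ and $(x',\nu')$ are uniformly bounded in $C^2$. If $\nu_0\geq0$, then $(x',\nu')$ differs by $O(e^{-r_p}+\sqrt s)$ in $C^2$ from the image of $(x,\nabla r_p)$ under the geodesic flow at time $\ell(p')$.
\end{enumerate}
\end{lem}

\begin{lem}\label{trace}
Let $\Omega$ be a region with stable CMC boundary and barycenter $p$. If $r_0$ is large, then $D\leq CI$.
\end{lem}
\begin{proof}
Suppose first that $p\notin\Sigma$. By Lemma \ref{pole}(i) and \eqref{bary}, the function $p'\mapsto|\Phi_{p'}\Omega|$ is harmonic and has a critical point at $p$.

The function $\Psi$ is even in $\nu$. By Lemma \ref{pole}(iii) and \eqref{angle}, we can therefore apply Lemma \ref{Psi} to $(x',\nu')$ with $\lambda=C(e^{-\rho}+\sqrt s)$. The first derivatives of $\int_{X\setminus\Phi_{p'}\Omega}\phi$ are boundary integrals, so they and the second derivatives are $O(\int_\Sigma e^{-\tau r})$. Thus, at $p'=p$, we have $|\nabla_{p'}V_g|\leq CI$ and
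\begin{equation}\label{lap}
\Delta_{p'}\mathcal F_H(\Phi_{p'}\Omega)\leq-D+CI+C\int_\Sigma e^{(2-\tau)r}s\leq-\frac D2+CI.
\end{equation}
The last step uses Young's inequality and $e^{(4-2\tau)r}\leq w$.

To correct the volume, we compose $\Phi_{p'}$ with the shift $r\mapsto r+t$. Since $\Omega$ is critical,
\[
H\,\partial_tV_g=\partial_t|\Sigma|_g=\int_\Sigma\dv_\Sigma\nabla r+o(|\Sigma|)\geq(Q-2-o(1))|\Sigma|.
\]
So, for each vector of an orthonormal basis of $T_pX$, a shift with speed $O(I/|\Sigma|)$ makes the corresponding variation preserve $V_g$ to first order. These speeds are bounded, and all second derivatives of $\mathcal F_H$ in $(p',t)$ are $O(|\Sigma|)$. The shifts therefore change the second variations by $O(I)$. Summing the stability inequalities and using \eqref{lap} gives the claim.

If $p\in\Sigma$, we use poles outside $\Sigma$ which converge to $p$. The gradient of $|\Phi_{p'}\Omega|$ at the pole then tends to zero, and the claim follows by dominated convergence.
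\end{proof}

\begin{prp}\label{round}
A sequence of regions with stable CMC boundaries and $r_0\to\infty$ is round, with the barycenters as centers. Moreover, on balls of a fixed radius, $\Sigma$ is a graph with uniform bounds on all derivatives.
\end{prp}
\begin{proof}
\emph{Step 1: the integral estimate.} Since $2\coth2t\leq h(t)/2$, we have
\[
\dv_\Sigma\nabla r_p\geq h(r_p)\big(1-\tfrac s2\big)\geq\tfrac12\big(h(r_p)+Q\big)-\tfrac Q2s.
\]
Let $\chi>0$ satisfy $|\nabla\chi|\leq\tau\chi$. We insert the field $\chi\nabla r_p$ in the first variation formula for $g$; a cutoff removes its singularity at $p$. Using \eqref{HQ}, the fact that $g-g_0=o(1)$ in $C^1$ on $\Sigma$, and H\"older's inequality for $\int_\Sigma\chi\sqrt s$, we obtain
\begin{equation}\label{fv}
\int_\Sigma\chi\Big(\frac{h(r_p)+Q}2-Q\nu_0\Big)\leq o(1)\int_\Sigma\chi\,h(r_p)+C\Big(\int_\Sigma\chi\Big)^{3/4}\big(D\sup_\Sigma\chi\big)^{1/4}.
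\end{equation}
Choose $\chi=w$. Lemmas \ref{weight} and \ref{trace} give $I\leq Ce^{-\sigma r_0}+o(1)I$. Hence
\[
D\leq CI\leq Ce^{-\sigma r_0}.
\]

\emph{Step 2: graph regularity.} Choose now $\chi=e^{-\tau d(x,\cdot)}$, with $x\in\Sigma$. By the divergence theorem $\int_\Sigma\chi\nu_0\leq C$, so \eqref{fv} gives $\int_\Sigma\chi h(r_p)\leq C$. The right hand side of \eqref{fv} therefore tends to zero, and uniformly in $x$
\begin{equation}\label{excess}
\int_{\Sigma\cap B_1(x)}\big(h(r_p)-Q\big)+\int_{\Sigma\cap B_1(x)}(1-\nu_0)\to0.
\end{equation}
The monotonicity formula bounds $|\Sigma\cap B_\delta(x)|$ from below for each $\delta>0$. Thus the first term shows that $\inf_\Sigma r_p\to\infty$.

Let $m=\dim\Sigma$ and let $\omega_m$ be the volume of the Euclidean unit $m$-ball. For fixed small $\delta$, \eqref{excess} and the divergence theorem for $\nabla r_p$ on $\Omega\cap B_\delta(x)$ give
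\[
|\Sigma\cap B_\delta(x)|\leq\int_{B_\delta(x)}h(r_p)+\int_{S_\delta(x)}\langle\nabla r_p,\nabla r_x\rangle^-+o(1)\leq(1+C\delta)\,\omega_m\delta^m+o(1).
\]
The mean curvature is bounded and the area ratios are close to one. By Allard's theorem \cite{Al}, $\Sigma$ is a graph with uniform $C^{1,1/2}$ bounds on balls of a fixed radius, and Schauder estimates give the higher bounds. Now \eqref{excess} implies that $\nu_0\to1$ uniformly. So a ray from $p$ can cross $\Sigma$ only by leaving $\Omega$. It follows that $p\in\Omega$ and that $\Sigma$ is a radial graph about $p$.

\emph{Step 3: the radius.} View $v=e^{(Q-2)r_p/2}|_\Sigma$ as a function on the unit sphere of $T_pX$, and define $R$ by $\bar v=e^{(Q-2)R/2}$. The area element of $\Sigma$ is comparable to $v^{2^*}d\theta$, and $s_1$ is comparable to $e^{-2r_p}|d_{\mathcal H}r_p|^2$. Hence $\int|d_{\mathcal H}v|^2d\theta\leq CD$, and \eqref{sob} becomes
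\[
\int_\Sigma\big|1-e^{(Q-2)(R-r_p)/2}\big|^{2^*}\leq CD^{2^*/2}\to0.
\]
Since $r_p$ is $1$-Lipschitz, the lower area bounds force $\sup_\Sigma|r_p-R|\to0$.
\end{proof}

\subsection{The energy of round hypersurfaces}
\begin{prp}\label{energy}
For a round sequence and $H=Q+o(1)$,
\[
E_H(\Omega)=a_0e^{-\sigma R}U(p)+o(e^{-\sigma r_0}).
\]
Moreover, $|U(p)|\leq Ce^{\sigma|p|}$ on $X$.
\end{prp}
\begin{proof}
We first reduce to the case of a ball. By \eqref{knn} and \eqref{angle},
\[
|\Psi(x,\nu)-\Psi(x,\nabla r_p)|\leq Ce^{(2-\tau)r}\sqrt s\,(e^{-\rho}+\sqrt s).
\]
The integral of the right hand side is $o(e^{-\sigma r_0})$, by the Cauchy-Schwarz inequality and
\begin{equation}\label{small}
\int_\Sigma e^{(2-\tau)r}s\leq\big(e^{(4-\tau)r_0}I\,D\big)^{1/2}=o(e^{-\sigma r_0}).
\end{equation}
By Lemma \ref{Psi}, $\Psi(x,\nabla r_p)$ and its derivative along the rays from $p$ are $O(w)$. The radial projection of $\Sigma$ to $S_R(p)$ moves points by $o(1)$ and has Jacobian $1+o(1)$. So it changes both terms of $E_H$ by $o(I)$, and we may assume that $\Omega=B_R(p)$.

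Write $S_R(p)$ as a graph $r=r(\theta)$ about $o$. On it $\rho\geq r_0$, so $dA=(a_0+o(1))e^{Qr}d\theta$ by \eqref{angle}. Therefore
\[
E_H=\int_\Sp\Big((a_0+o(1))\,e^{Qr(\theta)}\Psi(x,\nabla r_p)+H\int_{r(\theta)}^\infty\phi\,A\,dr\Big)d\theta,
\]
and the integrand is bounded by $Ce^{-\sigma r_0}\sin^{-2}\alpha$. Letting $r\to\infty$ in \eqref{angle} gives $|d_{\mathcal H}b_\theta(p)|\leq C/\sin\alpha$. So the integrand of $U(p)$ is bounded by $Ce^{\sigma|p|}\sin^{-2}\alpha$. This proves the bound on $U$. It also shows that it suffices to compare the two integrands on $\{\alpha\geq\alpha_0\}$, for each fixed $\alpha_0>0$.

On this set, by \eqref{cos}, $r_p-r-|p|$ is a smooth function of $(e^{-2r},e^{-2|p|},\theta,\xi)$ for large $r$, up to the boundary values $e^{-2r}=0$ and $e^{-2|p|}=0$. Hence, uniformly,
\[
r(\theta)=R-b_\theta(p)+o(1),\qquad\partial_rr_p=1+o(1),\qquad d_\theta r_p=d_\theta b_\theta(p)+o(1).
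\]
The integrand of $E_H$ thus equals
\[
a_0e^{-\sigma R}e^{\sigma b_\theta(p)}\Big(\phi_\infty-\frac12k_\infty\big(\theta,d_\theta b_\theta(p)\big)+\frac Q\sigma\phi_\infty+o(1)\Big).
\]
Since $1+Q/\sigma=\tau/\sigma$, the proof is complete.
\end{proof}

In particular,
\begin{equation}\label{Ulim}
U(p)=\lim_{R\to\infty}a_0^{-1}e^{\sigma R}E_{h(R)}(B_R(p)).
\end{equation}

\begin{prp}\label{center}
In the setting of Proposition \ref{round}, suppose that the mass is positive. Then the barycenters converge to $\zz$.
\end{prp}
\begin{proof}
For each term of the sequence choose a unit speed geodesic through $o$, and let $\gamma_t$, $|t|\leq1$, be the transvections along it. The regions $\gamma_t\Omega$ are round, with centers $\gamma_tp$ and radii $R$. By Proposition \ref{energy}, uniformly in $t$,
\begin{equation}\label{diff}
e^{\sigma(R-|p|)}E_H(\gamma_t\Omega)-a_0e^{-\sigma|p|}U(\gamma_tp)\to0.
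\end{equation}
By Lemma \ref{Psi} and \eqref{small}, the first term has bounded second derivative in $t$. So does the second term, by the same estimate for balls and \eqref{Ulim}. By interpolation we may differentiate \eqref{diff} at $t=0$.

The model area and volume are invariant under $\gamma_t$, and $\Omega$ is critical for $\mathcal F_H$. So the first term has derivative zero, and
\begin{equation}\label{bal}
\partial_t|_{t=0}\,U(\gamma_tp)=o(e^{\sigma|p|}).
\end{equation}
Suppose that $|p|\to\infty$ along a subsequence, and choose the geodesic from $o$ to $p$. For fixed $T>0$, convexity and the growth of $U$ give
\[
\partial_t|_{t=0}\,U(\gamma_tp)\geq\frac{U(p)-U(\gamma_{-T}p)}T\geq\frac{c-Ce^{-\sigma T}}T\,e^{\sigma|p|}.
\]
For large $T$ this contradicts \eqref{bal}. Thus $p$ is bounded. The generators of the transvections through $o$ span every tangent space, so \eqref{bal} gives $\nabla U(p)\to0$. Hence $p\to\zz$.
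\end{proof}

\section{The foliation}
From now on the mass is positive, $R$ is large, $p\in\overline{B_1(\zz)}$, and
\[
\varepsilon:=e^{(2-\tau)R}=o(e^{-2R}).
\]
Let $\gamma_p$ be the transvection along $[o,p]$ taking $o$ to $p$. We view functions on $\Sp$ as functions on $S_R(o)$, and $\|\cdot\|_j$ is the $C^{j,1/2}$ norm on this sphere, at unit scale. These spheres have uniformly bounded geometry, so local Schauder estimates are uniform in $R$. For small $u$ we set
\[
\Omega_u:=\{V(r)<V(R)+A(R)u(\theta)\},\qquad\mathcal W:=\Big\{u\in C^{2,1/2}:\ \int u\,\theta\,d\theta=0\Big\}.
\]
By \eqref{bary}, $\gamma_p\Omega_u$ has barycenter $p$ if and only if $u\in\mathcal W$. We define $\mathcal M_p(u)$ by
\[
\partial_t|_{t=0}\,\mathcal F_{h(R)}(\gamma_p\Omega_{u+t\psi})=A(R)\int\mathcal M_p(u)\,\psi\,d\theta .
\]
Explicitly, $\mathcal M_p(u)=(1+\phi)(H_g-h(R))$, evaluated on $\gamma_p\partial\Omega_u$. Let $\mathcal M^0$ be the same operator for $g_0$. Its derivatives are uniformly bounded on a fixed ball of $C^{2,1/2}$. Moreover $\mathcal M^0(0)=0$, and its linearization at $0$ is $L:=-\Delta_{S_R}-q(R)$.

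\subsection{Spectral analysis and error terms}
The Hopf fibers are great spheres of dimension $m_2$, and the vertical Laplacian of $\Sp$ commutes with the round one \cite{BB}. On spherical harmonics of degree $l$ its eigenvalues are $j(j+m_2-1)$ with $j\leq l$. So those of the horizontal Laplacian are
\[
l(l+m_1+m_2-1)-j(j+m_2-1)\geq lm_1.
\]
It follows that $L1=-q$ and $L\theta=0$, and that for large $R$
\begin{equation}\label{gap}
\int|\nabla u|^2d\theta\geq\frac32\,q\int u^2d\theta\qquad\text{if }u\in\mathcal W\text{ and }\bar u=0.
\end{equation}

\begin{lem}\label{inverse}
For $u\in\mathcal W$ we have $\|u\|_2\leq Ce^{2R}\|Lu\|_0$. There is $\delta>0$, independent of $R$, such that also $\|u\|_2\leq Ce^{2R}\|\mathcal M^0(u)\|_0$ if $\|u\|_2\leq\delta$.
\end{lem}
\begin{proof}
The area of $\partial\Omega_u$ is $A(R)\int\big(A(r)^2/A(R)^2+|du|^2_{S_r}\big)^{1/2}d\theta$, where $r=r(u)$. The derivative of $A(r)/A(R)$ in $u$ is $h(r)$, and $|q'|\leq Cq$. So $F:=\mathcal M^0(u)$ has the form $-\dv\mathbf a+\mathbf b$ on $S_R(o)$, with
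\begin{equation}\label{struct}
|\mathbf a-\nabla u|\leq C\delta|\nabla u|,\qquad|\mathbf b+qu|\leq C\delta q|u|+C|\nabla u|^2.
\end{equation}
The same is true of $F:=Lu$, and in that case we may rescale $u$ so that $\|u\|_2\leq\delta$.

Test the equation with $(u-\bar u)-\bar u$. For small $\delta$, \eqref{gap} gives $q\|u\|_{L^2(\Sp)}\leq4\sup|F|$. Next test with $|u|^{j-1}u$, $j\geq1$. Since $|d_{\mathcal H}u|\leq\sinh R\,|\nabla u|$, we find
\[
j\int|u|^{j-1}|d_{\mathcal H}u|^2d\theta\leq C\int\big(|u|+e^{2R}\sup|F|\big)|u|^j\,d\theta .
\]
Moser iteration, based on \eqref{sob}, yields
\[
\sup|u|\leq C\big(\|u\|_{L^2(\Sp)}+e^{2R}\sup|F|\big)\leq Ce^{2R}\sup|F|.
\]
Finally, Schauder estimates give $\|u\|_2\leq C(\sup|u|+\|F\|_0+\|u\|_2^2)$, and the last term is absorbed.
\end{proof}

\begin{lem}\label{error}
On a fixed ball of $C^{2,1/2}$, the map $\mathcal M_p-\mathcal M^0$ and each of its derivatives in $(u,p)$ are $O(\varepsilon)$. Moreover, $\mathcal M_p(0)$ and each of its derivatives in $p$ are $O(e^{-\tau R})$ in $C^{0,1/2}$.
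\end{lem}
\begin{proof}
The first claim follows from \eqref{decay}. For the second, let $(\phi,k)$ now refer to $\gamma_p^*g$, and let $\mathbf n$ be the unit normal field of the coordinate spheres in this metric. Their mean curvature is $(1+\phi)^{-1}\dv((1+\phi)\mathbf n)$.

By \eqref{decay}, $(1+\phi)\mathbf n=(1+f)\partial_r+Y$, where $f$ and its derivatives are $O(e^{-\tau r})$ and $Y$ is tangent to the spheres. The field $Y$ and its iterated Lie derivatives along rotations about $o$ have length $O(e^{(1-\tau)r})$. These rotations act transitively on $\Sp$. So, as a vector field on the round sphere, $Y$ is $O(e^{-\tau r})$ in every $C^j$, and so is $\dv Y$. The same argument applies to the derivatives in $p$.
\end{proof}

\subsection{The reduced energy}
Let $\Pi$ be the $L^2$ projection onto the orthogonal complement of the components of $\theta$. By Lemmas \ref{inverse} and \ref{error}, for a small fixed $c_0>0$ the map
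\[
u\mapsto-L^{-1}\Pi\big(\mathcal M_p(u)-Lu\big)
\]
is a contraction of $\{u\in\mathcal W:\|u\|_2\leq c_0e^{-2R}\}$. So this ball contains a unique $u_p$ such that
\begin{equation}\label{LS}
\mathcal M_p(u_p)=\langle\Lambda_p,\theta\rangle\qquad\text{for some }\Lambda_p\in T_oX,
\end{equation}
and $\|u_p\|_2=O(\varepsilon)$. Differentiating the projected equation and using $\varepsilon^2\leq e^{-\tau R}$, we see inductively that each derivative of $u_p$ in $p$ is also $O(\varepsilon)$. We set
\[
\Omega(p,R):=\gamma_p\Omega_{u_p},\qquad\mathcal G(p,R):=\mathcal F_{h(R)}(\Omega(p,R))-A(R)+h(R)V(R).
\]
For $R'$ near $R$ we can also solve \eqref{LS} over $S_R(o)$, with $h(R')$ in place of $h(R)$. By uniqueness, the resulting region is $\Omega(p,R')$. Hence $\Omega(p,R)$ is smooth in $R$. Its velocity $\dot u\in\mathcal W$ solves $\Pi D\mathcal M_p(u_p)\dot u=-q\,\Pi(1+\phi)$. Since $L1=-q$, Lemmas \ref{inverse} and \ref{error} give
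\begin{equation}\label{udot}
\dot u=1+O(e^{2R}\varepsilon)=1+o(1).
\end{equation}

\begin{lem}\label{reduced}
As $R\to\infty$, we have $e^{\sigma R}\mathcal G\to a_0U$ and $e^{\sigma R}\partial_R\mathcal G\to-\sigma a_0U$ in $C^2(\overline{B_1(\zz)})$.
\end{lem}
\begin{proof}
Balls are critical in the model. So $\mathcal G-E_{h(R)}(\Omega(p,R))$ and its derivatives in $p$ are $O(A(R)\varepsilon^2)=o(e^{-\sigma R})$. The regions $\Omega(p,R)$ are round, since $D=O(A(R)\varepsilon^2)$. Proposition \ref{energy} gives the first limit in $C^0$. By Lemma \ref{Psi} with $\lambda=C\varepsilon$, each derivative of $e^{\sigma R}\mathcal G$ in $p$ is bounded, and we conclude by interpolation.

For the second limit, \eqref{LS} and $\dot u\in\mathcal W$ give
\[
\partial_R\mathcal G=q\big(V_g(\Omega(p,R))-V(R)\big)=qA(R)\,\bar u_p-q\int_{X\setminus\Omega(p,R)}\phi .
\]
In particular, each derivative of $e^{\sigma R}\partial_R\mathcal G$ in $p$ is bounded. Integrating \eqref{LS} we find $q\bar u_p=\int\mathcal M_p(0)\,d\theta+O(\varepsilon^2)$. Therefore
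\[
\partial_R\mathcal G=\partial_t|_{t=0}\,E_{h(R)}(B_{R+t}(p))+o(e^{-\sigma R}).
\]
For $|t|\leq1$, the functions $t\mapsto e^{\sigma R}E_{h(R)}(B_{R+t}(p))$ are bounded in $C^2$ by Lemma \ref{Psi}. They converge uniformly to $a_0e^{-\sigma t}U(p)$ by Proposition \ref{energy}. Interpolation, first in $t$ and then in $p$, completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{reduced}, for large $R$ the function $\mathcal G(\cdot,R)$ has positive definite Hessian on $B_1(\zz)$ and a unique critical point $p(R)$ there. This point is smooth in $R$ and converges to $\zz$. We define
\[
\Sigma^R:=\partial\Omega(p(R),R).
\]
Then (iv) holds.

\medskip\noindent\textbf{Constant mean curvature.}
Let $e\in T_pX$, and let $\psi_e$ be the velocity of $\Omega(p,R)$ as $p$ moves in the direction $e$. We measure it in the coordinate $u$ of the fixed chart $\gamma_p$. The Killing field $K=\gamma_p^{-1}\partial_e\gamma_p$ satisfies
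\[
|K(o)|=|e|,\qquad\langle K,\partial_r\rangle=\langle K(o),\theta\rangle,\qquad|K|\leq Ce^{2r}|e|.
\]
The normal of $\partial\Omega_{u_p}$ is $\partial_r+O(\varepsilon)$, and $\partial_eu_p=O(\varepsilon|e|)$. Hence
\begin{equation}\label{psie}
\psi_e=\langle K(o),\theta\rangle+o(|e|).
\end{equation}
So the functions $\psi_e$ form a complement $\mathcal K$ of $\mathcal W$. At $p=p(R)$, the first variation of $\mathcal F_{h(R)}$ vanishes on $\mathcal W$ by \eqref{LS}, and on $\mathcal K$ by the choice of $p(R)$. Thus $\Sigma^R$ has constant mean curvature $h(R)$.

\medskip\noindent\textbf{The spheres form a foliation.}
Differentiating $\nabla\mathcal G(p(R),R)=0$ gives $\Hess\mathcal G\cdot\dot p=-\nabla\partial_R\mathcal G$. Since $\nabla U(\zz)=0$, Lemma \ref{reduced} shows that $\dot p\to0$. By \eqref{udot} and \eqref{psie}, the velocity of $\Sigma^R$ is
\[
\psi_*=\dot u+\psi_{\dot p}=1+o(1).
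\]
So the spheres move strictly outwards. By (iv) the regions they bound exhaust $M$, and (ii) follows.

\medskip\noindent\textbf{Strict stability.}
Let $\mathcal Q$ be the second variation of $\mathcal F_{h(R)}$ at $\Sigma^R$. On $\mathcal K$ it equals $\Hess\mathcal G$, which is positive definite. Since \eqref{LS} holds for every $p$, we have $\mathcal Q(\mathcal K,\mathcal W)=0$. Moreover
\[
\frac{\mathcal Q(\psi,\psi)}{A(R)}=\int\big(|\nabla\psi|^2-q\psi^2\big)d\theta+O(\varepsilon)\int\big(|\nabla\psi|^2+\psi^2\big)d\theta .
\]
By \eqref{gap} and $\varepsilon=o(q)$, this is positive definite on $\{\psi\in\mathcal W:\bar\psi=0\}$. Hence $\mathcal Q$ is positive definite on a subspace of codimension one.

Differentiating the CMC equation in $R$ gives $\mathcal Q(\psi_*,\cdot)=-q\,dV_g$, where $dV_g$ denotes the first variation of $V_g$. In particular $\mathcal Q(\psi_*,\psi_*)<0$. Suppose that $\psi\neq0$ preserves $V_g$ to first order and $\mathcal Q(\psi,\psi)\leq0$. Then $\mathcal Q\leq0$ on the plane spanned by $\psi$ and $\psi_*$. This plane meets the subspace above nontrivially, a contradiction. This proves (i).

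\medskip\noindent\textbf{Global uniqueness.}
If (iii) fails, there is a sequence of regions with stable CMC boundaries and $r_0\to\infty$, none of which is bounded by a leaf. By Propositions \ref{round} and \ref{center}, the barycenters $p$ converge to $\zz$, and $\Omega=\gamma_p\Omega_u$ with $u\in\mathcal W$ and $\|u\|_2\to0$.

We first adjust the radius. By the Cauchy-Schwarz inequality and $Q\geq4$,
\[
\int|\nabla u|^2d\theta\leq C\,(D/A(R))^{1/2}=o(e^{-2R}).
\]
Integrate the identity $\mathcal M_p(u)=(1+\phi)(H-h(R))$ over $\Sp$. By \eqref{struct} and Lemma \ref{error}, we get $H-h(R)=o(e^{-2R})$. Since $-h'$ is comparable to $e^{-2R}$, we can change $R$ by $o(1)$ so that $H=h(R)$. The properties $u\in\mathcal W$ and $\|u\|_2\to0$ are preserved.

Now $\mathcal M_p(u)=0$. Lemmas \ref{inverse} and \ref{error} give
\[
\|u\|_2\leq Ce^{2R}\|\mathcal M^0(u)-\mathcal M_p(u)\|_0\leq Ce^{2R}\big(e^{-\tau R}+\varepsilon\|u\|_2\big).
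\]
Thus $\|u\|_2=O(\varepsilon)$, and so $u=u_p$. Since $\Omega$ is critical for $\mathcal F_{h(R)}$, the point $p$ is critical for $\mathcal G(\cdot,R)$. Therefore $p=p(R)$ and $\partial\Omega=\Sigma^R$, a contradiction. \qed

\section{K\"ahler ends and center of mass}
By \eqref{Ulim}, the function $U$ does not depend on the origin $o$, and it is equivariant when the chart is composed with an isometry of $X$. In view of Theorem \ref{main}(iv), we call $\zz$ the \emph{center of mass} of $(M,g)$. We now compute it for the metrics \eqref{pot}.

Here $X=\mathbb CH^n$, $|z|=\tanh r$, $Q=2n$ and $\tau=Q+2$. Set $f:=(1-|z|^2)^na$, so that $e^{Qr}f$ is a smooth function of $(e^{-2r},\theta)$. With $\mathrm J$ the complex structure,
\[
g-g_0=T_f:=\tfrac14\big(\Hess f+\Hess f(\mathrm J\cdot,\mathrm J\cdot)\big),\qquad\tr T_f=\tfrac12\Delta f.
\]
The terms of order $e^{-Qr}$ in $\Delta f$ cancel, and $2Q>\tau$. So we can define
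\begin{equation}\label{mu}
\mu(\theta):=\lim_{r\to\infty}\tfrac14e^{\tau r}\Delta f=\lim_{r\to\infty}e^{\tau r}\log\frac{dV_g}{dV}.
\end{equation}

\subsection{The mass function}
\begin{lem}\label{kmass}
After pulling back by the map $r\mapsto r+\frac{Q-2}8f$, the metric \eqref{pot} is asymptotic to $\mathbb CH^n$ of order $2n+2$. Its mass function is
\[
U(p)=\frac{n+2}2\int_\Sp\mu(\theta)\,\frac{|1-\langle p,\theta\rangle_{\mathbb C}|^2}{1-\langle p,p\rangle_{\mathbb C}}\,d\theta+\mathrm{const},
\]
where $p$ is viewed as a point of the unit ball.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the ring of smooth functions of $(e^{-r},\theta)$. We use local orthonormal frames consisting of $\partial_r$, of horizontal fields of $\Sp$ divided by $\sinh r$, and of $\mathrm J\partial_r$. Call a symmetric $2$-tensor $T$ \emph{admissible} if all its components lie in $e^{-Qr}\mathcal C$, those of $T(\partial_r,\cdot)$ lie in $e^{-(Q+1)r}\mathcal C$, and $T(\partial_r,\partial_r)$ and $\tr T$ lie in $e^{-\tau r}\mathcal C$.

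The connection coefficients of the frame lie in $\mathcal C$. A Killing field $K$ extends smoothly to the closed ball and restricts to a contact field on the boundary. So the brackets of $K$ with the frame have coefficients in $\mathcal C$, and $d(Kr)$ has components in $e^{-r}\mathcal C$. Hence Lie derivatives along $K$ preserve admissibility. Since $2Q>\tau$, it follows that $g_0+T$ satisfies Definition \ref{def:as} whenever $T$ is admissible.

The tensor $T_f$ meets all these requirements except one: modulo $e^{-\tau r}\mathcal C$, we have $T_f(\partial_r,\partial_r)=\frac14Q(Q-2)f$. Let $Z=\frac{Q-2}8f\,\partial_r$. Modulo $e^{-2Qr}\mathcal C$, the pull-back adds the tensor
\[
\mathcal L_Zg_0=\tfrac{Q-2}8\big(df\otimes dr+dr\otimes df+2f\Hess r\big).
\]
It cancels the offending term, and its trace lies in $e^{-\tau r}\mathcal C$. This proves the first claim.

Terms of order $e^{-2Qr}$ do not contribute to \eqref{Ulim}. So we may replace $E_{h(R)}$ there by its linearization
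\[
\dot E(T)=\frac12\int_{S_R(p)}\tr_{S_R(p)}T+\frac{h(R)}2\int_{X\setminus B_R(p)}\tr T.
\]
By the divergence theorem, $\dot E(\mathcal L_Zg_0)$ is $h(R)$ times the flux of $Z$ at infinity, which does not depend on $p$. In $\dot E(T_f)$ we may replace $f$ by its average $\tilde f(r_p)$ under the stabilizer of $p$. Set $P(R):=\frac14\int_{X\setminus B_R(p)}\Delta f$. Then
\[
\tfrac14A\,\Delta\tilde f=-P',\qquad\tfrac14A\tilde f'=c_1-P,\qquad\tr_{S_R(p)}T_{\tilde f}=\tfrac14\big(\Delta\tilde f+(Q-2)\coth R\,\tilde f'\big),
\]
with $c_1$ independent of $p$. Up to a function of $R$ alone, we obtain
\[
\dot E(T_f)=-\tfrac12P'+\big(h(R)-\tfrac{Q-2}2\coth R\big)P.
\]
By \eqref{mu} and \eqref{cos}, both $2e^{2R}P$ and $-e^{2R}P'$ converge to $a_0\int\mu\,e^{2b_\theta(p)}d\theta$. Thus $U=\frac{Q+4}4\int\mu\,e^{2b_\theta}d\theta+\mathrm{const}$, which is the stated formula.
\end{proof}

\subsection{Proof of Corollary \ref{kahler}}
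By Lemma \ref{kmass} and Remark \ref{aspect}, it suffices to show that $\mu>0$ unless $M=\mathbb CH^n$. We use the classical maximum principle argument behind the Schwarz lemma for volume forms, see \cite{Ya}.

On a compact connected complex manifold of dimension $n\geq2$ with connected strictly pseudoconvex boundary, functions holomorphic near the boundary extend holomorphically to the interior \cite{KR}. So $z$ extends to a holomorphic map $\pi$ on $M$. It takes values in the unit ball by the maximum principle. The function $v:=\log(dV_g/\pi^*dV)$ is continuous with values in $(-\infty,\infty]$ and tends to $0$ at infinity. Where $v$ is finite, the formula for the Ricci form and the inequality of arithmetic and geometric means give
\begin{equation}\label{schwarz}
\Delta_gv=-\mathrm{Scal}_g-2(n+1)\tr_g\pi^*g_0\leq4n(n+1)\big(1-e^{-v/n}\big)\leq2\tau v.
\end{equation}
So $v$ has no negative minimum, and $v\geq0$. By the strong maximum principle, either $v\equiv0$ or $v>0$.

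In the first case equality holds in \eqref{schwarz}, so $\pi^*g_0=g$. Since $M$ is complete, $\pi$ is a covering of the ball, hence an isometry. In the second case, let $v_0=e^{-\tau r}+e^{-(\tau+1)r}$. For large $r$,
\[
\Delta_gv_0-2\tau v_0=(\tau+3+o(1))\,e^{-(\tau+1)r}>0.
\]
The maximum principle gives $v\geq cv_0$ near infinity for some $c>0$. By \eqref{mu}, $\mu\geq c$. \qed

\begin{rem}
The corollary applies to the $U(n)$-invariant metrics with $\mathrm{Scal}_g=-4n(n+1)$ on the blow-up of the ball at the origin. In the momentum construction \cite{HS} they have profile $x+x^2-c_2x^{2-n}+c_3x^{1-n}$, with constants chosen so that it vanishes with slope $1$ at a given $x_0>0$. These metrics approach $g_0$ only at the rate $e^{-2nr}$. This is why Definition \ref{def:as} lets the metric decay more slowly than its volume form.
\end{rem}

\appendix
\section{A computation in the solvable model}\label{app}
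We prove Lemma \ref{pole}. Let $a_t$ be the transvections along the ray from $p$ to $\vartheta$. Let $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$ be the nilradical of the Lie algebra of the stabilizer of $\vartheta$, so that $\mathrm{Ad}(a_t)=e^{jt}$ on $\mathfrak n_j$. The elements
\[
\gamma=\exp(v+v')\,a_\ell,\qquad(v,v',\ell)\in\mathfrak n_1\times\mathfrak n_2\times\mathbb R,
\]
form a group which acts simply transitively on $X$. We use $(v,v',\ell)$ as coordinates of $p'=\gamma p$; the coordinate $\ell$ is the function in the statement. In these coordinates
\[
g_0=d\ell^2+e^{-2\ell}|dv|^2+e^{-4\ell}\big|dv'-\tfrac12[v,dv]\big|^2.
\]
The algebra $\mathfrak n$ is of Heisenberg type \cite{CDKR}. In our normalization this gives $\sum_i|[e_i,Z]|^2=4m_2|Z|^2$ for $Z\in\mathfrak n_1$, where $\{e_i\}$ is an orthonormal basis of $\mathfrak n_1$. On functions independent of $v'$,
\[
\Delta=\partial_\ell^2-Q\,\partial_\ell+e^{2\ell}\sum_i\partial_{v_i}^2.
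\]

Write $x=a_tp$, with $t=r_p(x)$. The map $\gamma^{-1}\Phi_{p'}$ preserves $r_p$ and acts on the angular variable as $\gamma^{-1}$ acts on the ideal boundary. The Killing form identifies the cotangent space of the ideal boundary at $\vartheta$ with $\mathfrak n$. On it $\gamma^{-1}$ acts by
\begin{equation}\label{Ad}
\mathrm{Ad}(\gamma^{-1})(Z_1+Z_2)=e^{-\ell}Z_1+e^{-2\ell}\big(Z_2-[v,Z_1]\big).
\end{equation}
This map has determinant $e^{-Q\ell}$. So the Jacobian of $\Phi_{p'}$ is $e^{Q\ell}$, which is harmonic. This proves (i).

Let $\Theta$ be the Cartan involution at $p$. For $Y\in\mathfrak n_j$, the rotation field $Y+\Theta Y$ has the value $-2\sinh(jt)\,Y$ at $x$, in the left invariant frame. Its pairing with $Z\in\mathfrak n$ under the Killing form is a fixed multiple of $\langle Y,Z\rangle$. Hence, up to a fixed constant, the angular covector $Z_1+Z_2$ has components $(Z_1/\sinh t,\,Z_2/\sinh2t)$ at $x$. By \eqref{Ad}, $\Phi_{p'}$ carries the covector $(\nu_0,\nu_1,\nu_2)$ to
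\begin{equation}\label{nutilde}
\tilde\nu=\Big(\nu_0,\ e^{-\ell}\nu_1,\ e^{-2\ell}\Big(\nu_2-\frac{[v,\nu_1]}{2\cosh t}\Big)\Big)
\end{equation}
in the left invariant frame at $x'$. With $W:=|\tilde\nu|$, we have $\nu'=\tilde\nu/W$ and $J=e^{Q\ell}W$. At $p'=p$ we find $W=1$ and
\[
\tfrac12\partial_\ell W^2=-s_1-2s_2,\qquad\tfrac12\partial_\ell^2W^2=2s_1+8s_2,\qquad\tfrac12\sum_i\partial_{v_i}^2W^2=\frac{m_2s_1}{\cosh^2t}.
\]
Therefore
\[
\Delta J=\partial_\ell^2W+Q\,\partial_\ell W+\sum_i\partial_{v_i}^2W\leq(2+m_2-Q)s_1+(8-2Q)s_2-(s_1+2s_2)^2.
\]
Since $Q-m_2\geq3$ and $Q\geq4$, this proves (ii).

Finally, the point $a_{-t}x'$ has coordinates $(e^{-t}v,e^{-2t}v',\ell)$. Together with \eqref{nutilde}, this shows that $J$ and the image of $(x',\nu')$ under the isometry $a_{-t}$ are smooth functions of $(p',\nu,e^{-t})$, for $e^{-t}$ in the closed interval $[0,1]$. At $e^{-t}=0$ and $\nu=(1,0,0)$ we recover the orbit of the geodesic flow. This proves (iii). \qed

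\begin{thebibliography}{99}
\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem{BB} L. B\'erard-Bergery and J.-P. Bourguignon, \emph{Laplacians and Riemannian submersions with totally geodesic fibres}, Illinois J. Math. 26 (1982).
\bibitem{BH} H. Boualem and M. Herzlich, \emph{Rigidity at infinity for even-dimensional asymptotically complex hyperbolic spaces}, arXiv:math/0106112.
\bibitem{CCS} C. Cederbaum, J. Cortier and A. Sakovich, \emph{On the center of mass of asymptotically hyperbolic initial data sets}, Ann. Henri Poincar\'e 17 (2016).
\bibitem{CE} O. Chodosh and M. Eichmair, \emph{Global uniqueness of large stable CMC spheres in asymptotically Schwarzschild 3-manifolds}, Duke Math. J. 171 (2022).
\bibitem{CDKR} M. Cowling, A. Dooley, A. Kor\'anyi and F. Ricci, \emph{$H$-type groups and Iwasawa decompositions}, Adv. Math. 87 (1991).
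\bibitem{EK} M. Eichmair and T. Koerber, \emph{Foliations of asymptotically flat 3-manifolds by stable constant mean curvature spheres}, arXiv:2201.12081.
\bibitem{FL} R. L. Frank and E. H. Lieb, \emph{Sharp constants in several inequalities on the Heisenberg group}, Ann. of Math. 176 (2012).
\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).
\bibitem{He} M. Herzlich, \emph{Scalar curvature and rigidity of odd-dimensional complex hyperbolic spaces}, Math. Ann. 312 (1998).
\bibitem{HY} G. Huisken and S.-T. Yau, \emph{Definition of center of mass for isolated physical systems and unique foliations by stable spheres with constant mean curvature}, Invent. Math. 124 (1996).
\bibitem{HS} A. D. Hwang and M. A. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).
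\bibitem{Ka} D. Kalaj, \emph{The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type}, arXiv:2607.20055.
\bibitem{KR} J. J. Kohn and H. Rossi, \emph{On the extension of holomorphic functions from the boundary of a complex manifold}, Ann. of Math. 81 (1965).
\bibitem{MM} D. Maerten and V. Minerbe, \emph{A mass for asymptotically complex hyperbolic manifolds}, arXiv:0911.0306.
\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Constant curvature foliations in asymptotically hyperbolic spaces}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{Ne} C. Nerz, \emph{Existence and uniqueness of constant mean curvature foliations of general asymptotically hyperbolic 3-manifolds}, arXiv:1608.03742.
\bibitem{NT1} A. Neves and G. Tian, \emph{Existence and uniqueness of constant mean curvature foliation of asymptotically hyperbolic 3-manifolds}, Geom. Funct. Anal. 19 (2009).
\bibitem{NT2} A. Neves and G. Tian, \emph{Existence and uniqueness of constant mean curvature foliation of asymptotically hyperbolic 3-manifolds II}, J. Reine Angew. Math. 641 (2010).
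\bibitem{QT} J. Qing and G. Tian, \emph{On the uniqueness of the foliation of spheres of constant mean curvature in asymptotically flat 3-manifolds}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Ya} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. 100 (1978).
\bibitem{Ye} R. Ye, \emph{Foliation by constant mean curvature spheres on asymptotically flat manifolds}, arXiv:dg-ga/9709020.
\end{thebibliography}

\end{document}
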